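\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\T}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sM}{\mathsf M}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

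\begin{document}

\title[The Whitham--Boussinesq approximation for all times]{The Whitham--Boussinesq approximation of three-dimensional water waves holds for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the gravity water waves equations over a flat bottom and a quasilinear Whitham--Boussinesq system, in two horizontal dimensions, with nonlinearity parameter $\epsilon$ and shallow water parameter $\mu$. We prove that both systems have global, uniformly bounded, scattering solutions when $\epsilon\le c\sqrt\mu$. In this range the model approximates the water waves with an error $O(\epsilon\sqrt\mu)$, uniformly for $0\le t<\infty$, and this rate is optimal. In the long wave regime $\mu\sim\epsilon$, the result applies to data of any size once $\epsilon$ is small. There the model was known to exist up to times of order about $\epsilon^{-5/4}$ and to be accurate up to times of order $\epsilon^{-1}$.

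The proof combines a normal form for the energy with a trilinear estimate in spaces of bounded $p$-variation, $p<2$, which uses one angular derivative and is uniform at low frequencies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Let $\epsilon\in(0,1]$ be the ratio of amplitude to depth, and let $\mu\in(0,1]$ be the squared ratio of depth to wavelength. Irrotational gravity waves over a flat bottom are governed by
\begin{equation}\label{WW}
\left\{\begin{aligned}
&\partial_t\zeta-\mu^{-1}G_\mu[\epsilon\zeta]\psi=0,\\
&\partial_t\psi+\zeta+\frac\epsilon2|\nabla\psi|^2-\epsilon\mu\,
\frac{(\mu^{-1}G_\mu[\epsilon\zeta]\psi+\epsilon\nabla\zeta\cdot\nabla\psi)^2}{2(1+\epsilon^2\mu|\nabla\zeta|^2)}=0,
\end{aligned}\right.\qquad x\in\R^2;
\end{equation}
see \cite{Lannes}. Here $G_\mu[\epsilon\zeta]\psi=(\partial_y\Psi-\mu\epsilon\nabla\zeta\cdot\nabla\Psi)|_{y=\epsilon\zeta}$, where $\mu\Delta\Psi+\partial_y^2\Psi=0$ for $-1<y<\epsilon\zeta$, with $\Psi=\psi$ at the surface and $\partial_y\Psi=0$ at the bottom. The dispersion relation is
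\[
\Lambda_\mu(\xi)=|\xi|\sqrt{\T_\mu(\xi)},\qquad \T_\mu(\xi)=\frac{\tanh(\sqrt\mu|\xi|)}{\sqrt\mu|\xi|}.
\]
The Whitham--Boussinesq system of Hur and Pandey \cite{HP} couples this exact dispersion with the shallow water nonlinearity. Its two-dimensional version, for a curl-free velocity $\mathbf v=\nabla\phi$, is
\begin{equation}\label{WB}
\left\{\begin{aligned}
&\partial_t\eta+\dv\big((1+\epsilon\eta)\nabla\phi\big)=0,\\
&\partial_t\phi+\T_\mu(D)\eta+\frac\epsilon2|\nabla\phi|^2=0.
\end{aligned}\right.
\end{equation}
We study how long the solutions of these systems exist and how long they stay close to each other. The case of main interest is the long wave regime $\epsilon\sim\mu$.

\subsection{Former well-posedness results}
Hyperbolic methods give existence on the timescale $1/\epsilon$. This is due to Alvarez-Samaniego and Lannes \cite{AL} for \eqref{WW}, to Saut and Xu \cite{SX} for Boussinesq systems, and to Paulsen \cite{Paulsen} for \eqref{WB}. On that timescale, Whitham--Boussinesq systems approximate \eqref{WW} with an error $O(\mu\epsilon t)$; see Emerald \cite{Emerald}.

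Pilod, Selberg, Taki and Tesfahun \cite{PSTT} used refined Strichartz estimates to reach the time $\mu^{\frac14^-}\epsilon^{(-\frac32)^+}$ for \eqref{WB}, which is about $\epsilon^{-5/4}$ for long waves. Their paper is our starting point. They record a question of Saut, whether dispersion can lengthen the lifespan of Boussinesq-type systems in the long wave regime. They also ask whether \eqref{WB} remains accurate beyond the time $1/\epsilon$, and note that this requires a matching existence result for \eqref{WW}. Systems with surface tension were later treated in \cite{KT,TS}; the lifespan obtained in \cite{TS} for two-dimensional long waves is $\epsilon^{(-\frac32)^+}$.

Small three-dimensional water waves are global in infinite depth \cite{GMS,Wu}; see \cite{Zheng,IPT} for data that are not localized. Over a flat bottom with $\mu=1$, global existence was proved by Wang \cite{Wang}. As pointed out in \cite{FM}, results of this kind do not track the parameter $\mu$. One can nevertheless rescale Wang's theorem. It requires the Fourier transform of the data to be small in $L^\infty$, so for fixed $(\zeta_0,\psi_0)$ it applies to \eqref{WW} when $\epsilon/\mu$ is small. We know of no published global result for \eqref{WB}, nor of an error estimate between \eqref{WW} and \eqref{WB} that is uniform in time.

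\subsection{Main results}
We describe the solutions of the two systems by the complex unknowns
\[
U_{\rm ww}=\zeta+i\Lambda_\mu(D)\psi,\qquad U_{\rm wb}=\eta+i\T_\mu^{-\frac12}(D)|D|\phi .
\]
Both solve $\partial_tU+i\Lambda_\mu(D)U=0$ when $\epsilon=0$. Let $\Omega=x_1\partial_2-x_2\partial_1$. Fix a sufficiently large integer $N$. For real Schwartz functions $f,g$, set
\[
\mathcal D(f,g)=\norm{f+i|D|g}_{H^{N+1}\cap\dot H^{-1/4}}+\norm{\Omega(f+i|D|g)}_{H^{1}\cap\dot H^{-1/4}} .
\]

\begin{thm}[Global existence]\label{thm:global}
There are $c,C>0$, depending only on $N$, with the following property. Let $\epsilon,\mu\in(0,1]$, and consider \eqref{WW} or \eqref{WB} with real Schwartz data $(f,g)$ such that $\mathcal D=\mathcal D(f,g)$ satisfies
\begin{equation}\label{small}
\epsilon\,\mathcal D\le c\sqrt\mu .
\end{equation}
Then the smooth solution exists for all $t\ge0$, and the corresponding unknown $U$ satisfies
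\begin{equation}\label{bounds}
\sup_{t\ge0}\norm{U(t)}_{H^{N-1}}\le C\mathcal D,\qquad
\sup_{t\ge0}\norm{U(t)-e^{-it\Lambda_\mu(D)}U(0)}_{H^{N/10}}\le C\frac{\epsilon}{\sqrt\mu}\mathcal D^2 .
\end{equation}
Moreover, $e^{it\Lambda_\mu(D)}U(t)$ converges in $H^{N-1}$ as $t\to\infty$.
\end{thm}

\begin{thm}[Validity for all times]\label{thm:valid}
Let $\mathcal D=\mathcal D(\zeta_0,\psi_0)$ satisfy \eqref{small}. Solve \eqref{WW} with data $(\zeta_0,\psi_0)$ and \eqref{WB} with data $(\zeta_0,\T_\mu(D)\psi_0)$. Then
\[
\sup_{t\ge0}\norm{U_{\rm ww}(t)-U_{\rm wb}(t)}_{H^{N/10}}\le C\epsilon\sqrt\mu\,\mathcal D^2 .
\]
In particular, the same bound holds for $\zeta-\eta$ and for $\T_\mu(D)\nabla\psi-\mathbf v$.
\end{thm}

\begin{thm}[Optimality]\label{thm:sharp}
In Theorem \ref{thm:valid}, let $\psi_0=0$, and let $\widehat{\zeta_0}\not\equiv0$ be smooth, radial, nonnegative and supported in $1\le|\xi|\le\frac{11}{10}$. There is $c'>0$ such that, if $\mu$ and $\epsilon/\sqrt\mu$ are small enough, then at some time $t\sim1/\mu$,
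\[
\norm{U_{\rm ww}(t)-U_{\rm wb}(t)}_{L^2}\ge c'\epsilon\sqrt\mu,\qquad
\norm{U_{\rm ww}(t)-e^{-it\Lambda_\mu(D)}U_{\rm ww}(0)}_{L^2}\ge c'\frac{\epsilon}{\sqrt\mu}.
\]
\end{thm}

\begin{remark}
If $\mu\sim\epsilon$, then \eqref{small} holds for any given Schwartz data once $\epsilon$ is small. The lifespan is then infinite, and the error is $O(\epsilon^{3/2})$ for all times. This answers both questions in \cite{PSTT} for the two-dimensional system \eqref{WB} and such data. Already at $t=1/\epsilon$ the bound improves on $O(\mu\epsilon t)=O(\epsilon)$.
\end{remark}

\begin{remark}
By Theorem \ref{thm:sharp}, the total nonlinear effect is exactly of order $\epsilon/\sqrt\mu$, and \eqref{WB} is more accurate than linear theory by exactly a factor $\mu$. The borderline $\epsilon\sim\sqrt\mu$ is the scaling in which outgoing ring waves formally obey the cylindrical KdV equation \cite{Johnson}.
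\end{remark}

\begin{remark}
Compared with \cite{PSTT}, we need many derivatives, one angular derivative and a mild low-frequency condition. The Schwartz assumption is only qualitative. We prove nothing about the range $\epsilon\mathcal D\gg\sqrt\mu$, or about one horizontal dimension.
\end{remark}

\subsection{Strategy and outline}
Put $\delta=\sqrt\mu$. The change of unknowns
\begin{equation}\label{scaling}
h(t,x)=\epsilon\,\zeta(\delta t,\delta x),\qquad\varphi(t,x)=\epsilon\delta^{-1}\psi(\delta t,\delta x),
\end{equation}
and the same change for $(\eta,\phi)$, reduce both systems to $\epsilon=\mu=1$. The data now lie at frequency $\delta$, and their $L^2$-norm is at most of order $\nu_0=\epsilon\mathcal D/\delta$. So we need a theory for small $L^2$ data in which not even a factor $\log\delta$ is lost.

The difficulty is the quadratic interaction of two low frequencies $a\le b$, whose resonance function can be as small as $ab^2$. We split space into annuli $|x|\sim R$. For $R\le(ab^2)^{-1}$, local energy decay and a Sobolev inequality on annuli suffice, as in Keel, Smith and Sogge \cite{KSS}. For larger $R$, the two waves separate because their speeds differ, and we gain a power of $Rab^2$. To sum in $R$ we use spaces of bounded variation, following Koch and Tataru \cite{KoT} and the work of Hadac, Herr and Koch on KP-II \cite{HHK}. For earlier uses of angular regularity in quadratic problems, see \cite{GHN,HKO}.

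Our trilinear estimate takes inputs of bounded $q$-variation to an output of bounded $p$-variation, with $p<q<2$. It loses derivatives at high frequency. Since $p<q$, this loss can be removed by interpolation with a uniform energy bound. That bound comes from a modified energy in the spirit of \cite{HITW}, whose quartic errors are controlled by an $L^2_tL^\infty_x$ estimate as in \cite{Zheng}. For \eqref{WW} we use Alinhac's good unknown as in \cite{Lannes}.

Sections \ref{sec:lin} and \ref{sec:tri} contain the dispersive estimates. In Section \ref{sec:energy} we prove the energy estimate from four structural properties, which are checked for \eqref{WB} in Section \ref{sec:WB} and for \eqref{WW} in Section \ref{sec:WW}. The theorems are proved in Section \ref{sec:proofs}.

\subsection{Notation}
\begin{itemize}[leftmargin=2em]
\item We write $\T=\T_1(D)$, $\Lambda=\Lambda_1(D)$, $S(t)=e^{-it\Lambda}$ and $\cI F(t)=\int_0^tS(t-t')F(t')\,dt'$. Multipliers and their symbols share a letter. Also $u^+=u$, $u^-=\bar u$, and $(\cdot,\cdot)$ is the $L^2$ product.
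\item $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are radial Littlewood--Paley projections, $u_\lambda=P_\lambda u$, and $P_{>\lambda}=\sum_{\lambda'>\lambda}P_{\lambda'}$. A function \emph{has frequency $\lambda$} if its spectrum lies in $\lambda/2\le|\xi|\le2\lambda$. We always write $\ell=\lambda/\delta$ and $\ell_j=\lambda_j/\delta$.
\item A \emph{harmonic of order $n$} is a function of the form $f(r)e^{in\theta}$ in polar coordinates. We set $f^\sharp=(1-\Omega^2)^{3/8}f$. If $f=\sum f_n$ is the decomposition into harmonics, then
\begin{equation}\label{harm}
\sum_n\jb n^{1/8}\norm{f_n}\lesssim\norm{f^\sharp}
\end{equation}
for every rotation invariant Hilbert seminorm.
\item A multiplier $m$ is \emph{standard} if $|\partial^\gamma m(\xi)|\lesssim_\gamma|\xi|^{-|\gamma|}\jb\xi^2$.
\item A function \emph{has size $c$} if it is $O(c)$ in $L^\infty$ together with its spatial derivatives. A symbol $\sigma(x,\xi)$ \emph{has order $m$ and size $c$} if $|\partial_x^\beta\partial_\xi^\gamma\sigma|\lesssim c\jb\xi^{m-|\gamma|}$, and $\Op(\sigma)$ is its usual quantization. An operator has order $m$ and size $c$ if its norm from $H^s$ to $H^{s-m}$ is $O(c)$. In all three notions, $|s|$ and the number of derivatives are bounded by absolute constants.
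\item Implicit constants may depend on $N$, but not on $\epsilon$, $\mu$ or time. The symbol $\lesssim_*$ allows in addition an absolute power of $\jb b$, where $b$ is the largest frequency present. We fix an absolute constant $K\ge10$ exceeding all the powers that arise in this way.
\end{itemize}

\section{Dispersive estimates for the linear equation}\label{sec:lin}

\subsection{The dispersion relation}
The function $\Lambda(\rho)=\sqrt{\rho\tanh\rho}$ satisfies (see, e.g., \cite{PSST})
\begin{equation}\label{Lam}
\Lambda'\sim\jb\rho^{-\frac12},\qquad-\Lambda''\sim\rho\jb\rho^{-\frac52},\qquad|\Lambda^{(k)}|\lesssim_k\rho^{1-k}\jb\rho^{-\frac12}.
\end{equation}
Suppose that $\xi_1+\xi_2+\xi_3=0$, and that the lengths $\rho_j=|\xi_j|$ are in increasing order. Since $\Lambda$ is increasing and $\rho_3\le\rho_1+\rho_2$, for all signs we have
\begin{equation}\label{res}
\Big|\sum_j\pm\Lambda(\rho_j)\Big|\ge\Lambda(\rho_1)+\Lambda(\rho_2)-\Lambda(\rho_1+\rho_2)
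=\int_0^{\rho_1}\!\!\int_0^{\rho_2}|\Lambda''(s+s')|\,ds\,ds'\gtrsim\frac{\rho_1\rho_3^2}{\jb{\rho_3}^3}.
\end{equation}

\subsection{Estimates on annuli}
Let $f$ and $g$ have frequencies $\lambda_1$ and $\lambda_2$, and put $a=\min(\lambda_1,\lambda_2)$, $b=\max(\lambda_1,\lambda_2)$. We partition the plane into $\cO_{1/a}=\{|x|\le1/a\}$ and $\cO_R=\{R/2<|x|\le R\}$ for dyadic $R>1/a$. For a function $f$ of frequency $\lambda$, set
\[
|f|_R^2=\sum_{k=0}^2\lambda^{-2k}\norm{\nabla^kf}^2_{L^2(|x|\le R)}\lesssim\norm f_{L^2}^2 .
\]

\begin{lem}\label{lem:local}
For all $R\ge1/a$,
\begin{align}
\big\lVert\,|S(t)f|_R\big\rVert_{L^2_t}&\lesssim_*R^{\frac12}\norm f_{L^2},\label{LE}\\
\norm{fg}_{L^2(\cO_R)}&\lesssim(a/R)^{\frac12}|f^\sharp|_R\,|g|_R.\label{prod}
\end{align}
\end{lem}

\begin{proof}
Split $\hat f$ into four pieces, on each of which $\pm\xi_j\ge|\xi|/2$ for some $j$ and sign. The change of variable $\xi_j\mapsto\Lambda(\xi)$ and Plancherel's theorem bound each piece of $S(t)f$ in $L^\infty_{x_j}L^2_{t,x_{3-j}}$ by $\jb{\lambda_1}^{1/4}\norm f_{L^2}$. This gives \eqref{LE}.

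If $w$ has frequency $a$ and $R>1/a$, the one-dimensional Sobolev inequality gives
\begin{equation}\label{trace}
\sup_{R/2<r\le R}\norm{w(r,\cdot)}_{L^2_\theta}\lesssim(a/R)^{\frac12}|w|_R .
\end{equation}
The two-dimensional one gives $\norm w_{L^\infty(\cO_{1/a})}\lesssim a|w|_{1/a}$. If $f$ is a harmonic, then $|f|$ is radial, and \eqref{prod} with $f$ in place of $f^\sharp$ follows by applying these bounds to the factor of frequency $a$. We sum over the harmonics by \eqref{harm}.
\end{proof}

\begin{lem}\label{lem:str}
Let $f$ have frequency $\lambda$. If $f$ is a harmonic of order $n$ and $R>1/\lambda$, then, with an absolute constant $C$,
\begin{equation}\label{strR}
\norm{S(t)f}_{L^2_tL^\infty(R/2<|x|\le R)}\lesssim_*\lambda^{\frac12}\min\big\{1,\jb n^C(R\lambda^3)^{-\frac14}\big\}\norm f_{L^2}.
\end{equation}
For general $f$ we have $\norm{S(t)f}_{L^2_tL^\infty_x}\lesssim_*\lambda^{1/4}\norm{f^\sharp}_{L^2}$.
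\end{lem}

\begin{proof}
The first bound in the minimum follows from \eqref{LE} and \eqref{trace}. For the second we use $TT^*$. The kernel is
\[
k(t,r,r')=\int e^{-it\Lambda(\rho)}J_n(r\rho)J_n(r'\rho)\chi(\rho/\lambda)\,\rho\,d\rho,\qquad r,r'\sim R,\quad\chi\in C_c^\infty(0,\infty).
\]
Stationary phase on the circle gives $J_n(y)=\sum_\pm e^{\pm iy}\beta_\pm(y)$ for $y\gtrsim1$, with $|\beta_\pm^{(j)}(y)|\lesssim\jb n^Cy^{-1/2-j}$ for $j\le2$. By \eqref{Lam} and van der Corput's lemma, $|k|\lesssim_*\jb n^{2C}R^{-1}(\lambda|t|)^{-1/2}$. If $|t|\gg R\jb\lambda^{1/2}$, two integrations by parts give $|k|\lesssim_*\jb n^{2C}R^{-1}\lambda^{-1}t^{-2}$. Hence
\[
\int\sup_{r,r'}|k|\,dt\lesssim_*\jb n^{2C}(R\lambda)^{-\frac12},
\]
and Young's inequality proves \eqref{strR}. On the ball $|x|\le1/\lambda$ the bound $\lambda^{1/2}$ holds as well. The sum over $R$ is therefore $\lesssim_*\lambda^{1/2}\log(2+\jb n/\lambda)\lesssim_*\lambda^{1/4}\jb n^{1/8}$, and \eqref{harm} gives the last assertion.
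\end{proof}

The gain in \eqref{strR} begins only at $R=\lambda^{-3}$. For a product of two waves it begins earlier.

\begin{lem}\label{lem:bil}
There is an absolute constant $\kappa\in(0,\frac12)$ such that, if $R>1/a$ and $Rab^2\ge1$, then
\[
\norm{S(t)f\,S(t)g}_{L^2(\R\times\cO_R)}\lesssim_*a^{\frac12}(\lambda_1/a)^{\frac18}(Rab^2)^{-\kappa}\norm{f^\sharp}_{L^2}\norm g_{L^2}.
\]
\end{lem}

\begin{proof}
Let $f$ be a harmonic of order $n$, let $\norm f_{L^2}=\norm g_{L^2}=1$, and put $u=S(t)f$, $w=S(t)g$. The proof of Lemma \ref{lem:local} gives $\norm{uw}_{L^2(\R\times\cO_R)}\lesssim_*a^{1/2}$. We claim that
\begin{equation}\label{claim}
\norm{uw}_{L^2(\R\times\cO_R)}\lesssim_*\jb n^C\lambda_1^{\frac12}(Rab^2)^{-\frac16}.
\end{equation}
The lemma follows by taking a geometric mean of the two bounds, with a small weight on \eqref{claim}, and using \eqref{harm}.

If $\lambda_1>b/64$, then \eqref{claim} follows from \eqref{strR}. So let $\lambda_1=a\le b/64$, and write $\hat f=f_0(\rho)e^{in\vartheta}$, so that $\norm{f_0}_{L^2(d\rho)}\sim a^{-1/2}$. Partition the circle into arcs $\Gamma$ of length comparable to, and at most,
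\[
\theta_0=\tfrac1{10}\min(1,b)(Rab^2)^{-\frac13}.
\]
Let $\chi_\Gamma(\vartheta)$ equal $1$ within distance $\theta_0$ of $\Gamma\cup(\Gamma+\pi)$ and vanish beyond distance $2\theta_0$, with $|\chi_\Gamma'|\lesssim1/\theta_0$. Put $u_\Gamma=\chi_\Gamma(D)u$. At a point $x=(r,\theta)\in\cO_R$ with $\theta\in\Gamma$ we split $u=(u-u_\Gamma)+u_\Gamma$.

\subsubsection*{Control of $u-u_\Gamma$}
An integration by parts in $\vartheta$ gives
\[
|u-u_\Gamma|(t,x)\lesssim\frac1r\int\Big|\partial_\vartheta\frac{e^{in\vartheta}(1-\chi_\Gamma)}{\sin(\vartheta-\theta)}\Big|\,\big|u_*(t,r\cos(\vartheta-\theta))\big|\,d\vartheta
\lesssim\frac{\jb n}{R\theta_0}\sup_{|y|\le R}|u_*(t,y)|,
\]
where $u_*(t,y)=\int e^{iy\rho-it\Lambda(\rho)}f_0(\rho)\,d\rho$. By Sobolev's inequality in $y$ and Plancherel's theorem in $t$, the supremum has $L^2_t$-norm $\lesssim_*(aR)^{1/2}\norm{f_0}_{L^2}\sim R^{1/2}$. Since $\norm{w(t)}_{L^2}=1$, the contribution of this part to \eqref{claim} is
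\[
\lesssim_*\jb n\,\theta_0^{-1}R^{-\frac12}\lesssim_*\jb n\,a^{\frac12}(Rab^2)^{-\frac16}.
\]

\subsubsection*{Control of $u_\Gamma$}
Let $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $u_\vartheta=\int e^{i\rho e_\vartheta\cdot x-it\Lambda(\rho)}f_0(\rho)\rho\,d\rho$. By the Cauchy--Schwarz inequality,
\[
\sum_\Gamma\norm{u_\Gamma w}^2_{L^2(\R^3)}\lesssim\theta_0\int_0^{2\pi}\norm{u_\vartheta w}^2_{L^2(\R^3)}\,d\vartheta .
\]
For fixed $\vartheta$, the map $(\rho,\xi)\mapsto(\rho e_\vartheta+\xi,\Lambda(\rho)+\Lambda(\xi))$ has Jacobian
\[
J=\Lambda'(\rho)-\Lambda'(|\xi|)\cos\angle(e_\vartheta,\xi)\gtrsim_*b^2+\angle(e_\vartheta,\xi)^2
\]
for $\rho\le2a$ and $b/4\le|\xi|\le4b$, by \eqref{Lam}. It is injective on the supports, because its second component increases with $\rho$ when the first is fixed. Plancherel's theorem gives
\[
\norm{u_\vartheta w}_{L^2}^2\sim\iint J^{-1}|f_0(\rho)|^2\rho^2|\hat g(\xi)|^2\,d\rho\,d\xi .
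\]
Since $\int J^{-1}d\vartheta\lesssim_*1/b$, we obtain $\sum_\Gamma\norm{u_\Gamma w}_{L^2}^2\lesssim_*a\theta_0/b\le a(Rab^2)^{-1/3}$. This proves \eqref{claim}.
\end{proof}

\section{A trilinear estimate}\label{sec:tri}

\subsection{Functions of bounded variation}
For a right-continuous $u:[0,T]\to L^2$ and $1<r<\infty$, let
\[
\norm u_{V^r}=\sup_t\norm{u(t)}_{L^2}+\sup_{t_0<t_1<\dots}\Big(\sum_k\norm{S(-t_{k+1})u(t_{k+1})-S(-t_k)u(t_k)}_{L^2}^r\Big)^{\frac1r}.
\]
We extend functions by zero outside $[0,T)$, which changes this norm by at most a constant factor. We use the following facts; see \cite[Section 2]{HHK}.
\begin{enumerate}[label=(V\arabic*),leftmargin=3em]
\item If $p<q$, then $\norm u_{V^q}\lesssim\norm u_{V^p}^{p/q}\norm u_{L^\infty L^2}^{1-p/q}\le\norm u_{V^p}$.
\item If $q<2$, then $u=\sum c_j\mathsf a_j$ with $\sum|c_j|\lesssim\norm u_{V^q}$. Each $\mathsf a_j$ has the form $\sum_k\mathbf 1_{I_k}(t)S(t)f_k$, with disjoint intervals $I_k$ and $\sum\norm{f_k}_{L^2}^2\le1$. Hence linear and bilinear $L^2_t$ estimates for free waves extend to $V^q$.
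\item For $M>0$, convolution of $S(-t)u(t)$ in time gives a splitting $u=u^{\rm lo}+u^{\rm hi}$. Both parts are bounded in $V^r$, the space-time spectrum of $u^{\rm lo}$ lies in $|\tau+\Lambda(\xi)|\le M/4$, and $\norm{u^{\rm hi}}_{L^r_tL^2_x}\lesssim M^{-1/r}\norm u_{V^r}$.
\item $\norm{\cI F}_{V^r}\lesssim\sup\big\{|\int_0^T(F,w')\,dt|:\norm{w'}_{V^{r'}}\le1\big\}\le\norm F_{L^1L^2}$, where $1/r+1/r'=1$.
\end{enumerate}
Here (V1) is immediate, and (V4) follows by testing against piecewise free waves. From now on we fix
\[
p=\frac2{1+\kappa}<q<2,\qquad\norm u_\sharp=\norm u_{V^q}^{\frac14}\big(\norm u_{V^q}+\norm{\Omega u}_{V^q}\big)^{\frac34}.
\]
H\"older's inequality gives $\norm{u^\sharp}_{V^q}\lesssim\norm u_\sharp$. If $m$ is standard, so is $[\Omega,m(D)]$. Therefore $\norm{m(D)u_\lambda}_\sharp\lesssim_*\norm{u_\lambda}_\sharp$.

\begin{prop}\label{prop:tri}
Let $u,w,w'$ have frequencies $\lambda_1,\lambda_2,\lambda_3$. Put $a=\min(\lambda_1,\lambda_2)$, $b=\max(\lambda_1,\lambda_2)$ and $a_0=\min(a,\lambda_3)$. Then, for all signs,
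\[
\Big|\int_0^T\!\!\int u^\pm w^\pm w'^\pm\,dx\,dt\Big|\lesssim_*\frac1b\Big(\frac a{a_0}\Big)^{\frac12}\Big(\frac{\lambda_1}a\Big)^{\frac18}\norm u_\sharp\norm w_{V^q}\norm{w'}_{V^{p'}} .
\]
\end{prop}

\begin{proof}
We may assume that $\lambda_3\lesssim b$ and that the three norms equal $1$. Apply (V3) with $M=c\,a_0b^2\jb b^{-3}$, where $c$ is small. Note that $M\le\min(a,ab^2)$. By \eqref{res}, the product of the three low parts has integral zero. It suffices to bound the integrals for
\[
(u^{\rm hi},w,w'),\qquad(u^{\rm lo},w^{\rm hi},w'),\qquad(u^{\rm lo},w^{\rm lo},w'^{\rm hi})
\]
by $(a/M)^{1/2}(\lambda_1/a)^{1/8}$. We split each of them over the sets $\cO_R$.

By \eqref{LE}, (V2) and interpolation with the trivial $L^\infty_t$ bound, the functions $|u^\sharp|_R$ and $|w|_R$ have $L^r_t$-norm $\lesssim_*R^{1/r}$ for $r\ge2$. With \eqref{prod} this gives
\begin{equation}\label{L1}
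\norm{uw}_{L^1_tL^2(\cO_R)}\lesssim_*(aR)^{\frac12}=(a/M)^{\frac12}(RM)^{\frac12}.
\end{equation}
The same holds for the high and low parts. This settles the sum over $R\le1/M$.

Let $R>1/M$. In the first two integrals we use \eqref{prod}, placing the high part in $L^q_t$, the other of $u,w$ in $L^{q'}_t$, and $w'$ in $L^\infty_tL^2_x$. We get
\[
(a/R)^{\frac12}M^{-\frac1q}R^{1-\frac1q}=(a/M)^{\frac12}(RM)^{\frac12-\frac1q}.
\]
In the third integral we place $w'^{\rm hi}$ in $L^{p'}_tL^2_x$. We estimate $u^{\rm lo}w^{\rm lo}$ in $L^p_tL^2(\cO_R)$ by interpolating between \eqref{L1} and Lemma \ref{lem:bil}, which applies by (V2). Since $\frac1p=\kappa+\frac{1-\kappa}2$ and $ab^2\ge M$, we get
\[
M^{-\frac{1-\kappa}2}(aR)^{\frac\kappa2}\Big(a^{\frac12}(\lambda_1/a)^{\frac18}(RM)^{-\kappa}\Big)^{1-\kappa}
\le(a/M)^{\frac12}(\lambda_1/a)^{\frac18}(RM)^{-\kappa(\frac12-\kappa)}.
\]
Both bounds are summable over dyadic $R>1/M$.
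\end{proof}

\subsection{Estimates for quadratic terms}
Fix $L$ so large that
\begin{equation}\label{L}
(L+K)\,p/q+2\le L .
\end{equation}
With the weight $\mathrm w_s(\lambda)=\ell^{-1/4}+\ell^s$, we define
\[
\norm u_{X^s}^2=\sum_\lambda\mathrm w_s(\lambda)^2\jb\lambda^{-2L}\norm{u_\lambda}_{V^q}^2,\qquad
\norm u_{Y^s}^2=\sum_\lambda\mathrm w_s(\lambda)^2\jb\lambda^{-2L-2K}\norm{u_\lambda}_{V^p}^2 .
\]
The integer $N$ is large compared with $K$, $L$ and the absolute constant $k_0$ of Section \ref{sec:energy}. We will often use that $\jb\lambda\le\jb\ell$.

\begin{definition}
A symmetric real-bilinear operator $Q(u,w)$ \emph{has degree $j\in\{0,2\}$} if it is a finite sum of terms
\[
|D|^{1+j_0}m_0(D)\big(|D|^{j_1}m_1(D)u^\pm\cdot|D|^{j_2}m_2(D)w^\pm\big),
\]
where the $m_i$ are standard, $j_i\ge0$ and $j_0+j_1+j_2=j$.
\end{definition}

\begin{cor}\label{cor:Q}
Let $Q$ have degree $j$, and suppose that
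\begin{equation}\label{env}
\norm{u_\lambda}_\sharp\lesssim\nu\min(\ell^{1/4},\ell^{-N/5})\quad\text{for all }\lambda .
\end{equation}
If $0\le s\le N/8-j$, then $\norm{\cI Q(u,w)}_{Y^s}\lesssim\nu\delta^j\norm w_{X^{s+j}}$. If $j=0$, then also $\norm{\cI Q(u,u)}_{Y^N}\lesssim\nu\norm u_{X^N}$.
\end{cor}

\begin{proof}
In a nonzero interaction, either $\lambda_3\sim b$ and $a_0\sim a$, or $\lambda_3\ll b\sim a$. In both cases $\lambda_3b^{-1}(a/a_0)^{1/2}\sim(\lambda_3/b)^{1/2}$. So (V4) and Proposition \ref{prop:tri} give
\[
\mathrm w_s(\lambda_3)\norm{P_{\lambda_3}\cI Q(u_{\lambda_1},w_{\lambda_2})}_{V^p}
\lesssim\delta^j\jb b^K\mathrm w_{s+j}(b)\Big(\frac{\lambda_3}b\Big)^{\frac14}\Big(\frac{\lambda_1}a\Big)^{\frac18}\norm{u_{\lambda_1}}_\sharp\norm{w_{\lambda_2}}_{V^q}.
\]
If $\lambda_1\ll\lambda_2$, then $\lambda_3\sim\lambda_2$, and we use $\sum\norm{u_{\lambda_1}}_\sharp\lesssim\nu$. If $\lambda_1\sim\lambda_2$, we sum first over $\lambda_3\lesssim b$, and use $\sum\jb{\lambda_1}^{K+L}\norm{u_{\lambda_1}}_\sharp\lesssim\nu$. These two cases need no restriction on $s$. By symmetry, they suffice for $Q(u,u)$.

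If $\lambda_1\gg\lambda_2$, the sum is at most
\[
\delta^j\norm w_{X^{s+j}}\sum_{\lambda_2}\frac{\ell_2^{-1/8}}{\mathrm w_0(\lambda_2)}\ \sum_{\lambda_1}\jb{\ell_1}^{K+L}\,\mathrm w_{s+j}(\lambda_1)\,\ell_1^{\frac18}\norm{u_{\lambda_1}}_\sharp
\lesssim\nu\delta^j\norm w_{X^{s+j}},
\]
since $s+j\le N/8$.
\end{proof}

\section{Energy estimates for a generic system}\label{sec:energy}

\subsection{The common structure of the two systems}
Let $(h,\varphi)$ be a smooth solution on $[0,T]$ of either system with $\epsilon=\mu=1$. Put $(\cA_0,\cG_0)=(\T,1)$ for \eqref{WB} and $(\cA_0,\cG_0)=(1,\T)$ for \eqref{WW}, and define
\[
\mathcal U(f,g)=\cA_0^{\frac12}f+i\cG_0^{\frac12}|D|g,\qquad u=\mathcal U(h,\varphi),\qquad A(t)=\sum_\lambda\jb\ell^{k_0}\norm{u_\lambda(t)}_{L^\infty}.
\]
The absolute constant $k_0$ is chosen large enough to cover all derivatives used in the symbolic calculus below. Thus $h$ and $v=\nabla\varphi$ have size $A$, and their gradients have size $\delta A$.

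Let $B=0$ for \eqref{WB}, and let $B$ be the vertical velocity \eqref{BV} for \eqref{WW}. For a differential operator $Z$, the associated good unknown is
\[
W_Z=\mathcal U(Zh,Z\varphi-BZh),\qquad W_\gamma=W_{\partial^\gamma}.
\]
Let $\mathcal Z=\{\Omega\}\cup\{\delta^{-N}\partial^\alpha:|\alpha|=N\}$. In Sections \ref{sec:energy}--\ref{sec:WW} we assume that, for a small $\nu$,
\begin{equation}\label{boot}
\norm u_{X^N}+\norm{\Omega u}_{X^0}+\max_{Z\in\mathcal Z}\norm{W_Z}_{L^\infty L^2}\le\nu .
\end{equation}
Then $\norm{u_\lambda}_\sharp\lesssim\nu\jb\lambda^L\min(\ell^{1/4},\ell^{-N/4})$, so both $u$ and $\T^{-1/2}u$ satisfy \eqref{env}. Lemma \ref{lem:str}, (V2) and Bernstein's inequality give
\begin{equation}\label{A}
\norm A_{L^2(0,T)}+\norm A_{L^\infty(0,T)}\lesssim\nu\delta^{\frac14}.
\end{equation}
We also have $\norm{Zu}_{X^0}\lesssim\nu$ for $Z\in\mathcal Z$, and $\norm u_{H^{11}}+\delta^{-1}\norm{\nabla u}_{H^{11}}\lesssim\nu$.

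\begin{definition}\label{def:adm}
A form $\cC(u,w,w')=\sum_\lambda\cC_\lambda(u,w,w')$ is \emph{admissible} if the following hold uniformly in $\lambda$.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item $\cC_\lambda$ is a sum of boundedly many terms $\int m_1(D)u_\lambda^\pm\,m_2(D)w^\pm\,m_3(D)w'^\pm dx$. Two of the multipliers are standard, and the remaining one is $|\xi|$ times a standard multiplier.
\item For each choice of signs, the total symbol $m_\lambda(\xi_1,\xi)=\sum m_1(\xi_1)m_2(\xi)m_3(-\xi_1-\xi)$ satisfies
\[
|\partial_{\xi_1}^\beta\partial_\xi^\gamma m_\lambda|\lesssim\lambda^{1-|\beta|}\jb\lambda^2|\xi|^{-|\gamma|}\qquad\text{for }|\xi_1|\sim\lambda,\ |\xi|\gg\jb\lambda .
\]
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:S}
Under \eqref{boot}, both systems have the following properties.
\begin{enumerate}[label={\rm(S\arabic*)},leftmargin=3em]
\item We have $(\partial_t+i\Lambda)u=\mathcal N=Q(u,u)+\cR$. Here $\mathcal N$ is a sum of terms $|D|m(D)\mathcal F$, with $m$ standard and $\mathcal F$ of size $A^2$. The operator $Q$ is rotation invariant of degree $0$, and its symbols satisfy
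\[
|\partial_{\xi_1}^\beta\partial_\xi^\gamma Q(\xi_1,\xi)|\lesssim|\xi_1|^{-|\beta|}\jb{\xi_1}^2|\xi|^{1-|\gamma|}\qquad\text{for }|\xi|\gg\jb{\xi_1}.
\]
Moreover, $\norm{|D|^{-1}\cR}_{L^2}\lesssim\delta A^2\nu$ and $\norm{|D|^{-1}Z\cR}_{H^{-2}}\lesssim A^2\nu$ for $Z\in\mathcal Z$.
\item For $Z\in\mathcal Z$ and $|\beta|=N-1$,
\[
\norm{W_Z-Zu}_{H^{-1/2}}\lesssim A\nu,\qquad
\delta\norm{W_\beta-\partial^\beta u}_{L^2}+\norm{\partial_jW_\beta-W_{\beta+e_j}}_{L^2}\lesssim A\nu\delta^N .
\]
\item For $Z\in\mathcal Z$, the functions $\dot h=Zh$ and $\omega=Z\varphi-BZh$ solve
\begin{equation}\label{linsys}
\partial_t\dot h+\dv(V\dot h)+\dv(\cG\nabla\omega)=f,\qquad\partial_t\omega+V\cdot\nabla\omega+\cA\dot h=g .
\end{equation}
The source $F_Z=\mathcal U(f,g)$ vanishes for $Z=\Omega$. For $Z=\delta^{-N}\partial^\alpha$,
\[
F_Z=\delta^{-N}\sum_{0<\gamma<\alpha}\binom\alpha\gamma Q(u_{(\gamma)},u_{(\alpha-\gamma)})+O_{L^2}(A^2\nu),
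\]
where $u_{(\gamma)}=W_\gamma$ if $|\gamma|=N-1$, and $u_{(\gamma)}=\partial^\gamma u$ otherwise.
\item The field $V$ is real and $V-v$ has size $A^2$. The operators $\cA,\cG$ are real and self-adjoint. Up to operators of size $A$ and one order lower, $\cA-\cA_0=\Op(\mathfrak a)$ and $\cG-\cG_0=\Op(\mathfrak g)$. The symbols $\mathfrak a,\mathfrak g$ are Hermitian and have the orders of $\cA_0,\cG_0$. They and their time derivatives have size $A$. Finally, for an admissible $\cC$,
\[
((\partial_t\cA)\dot h,\dot h)+((\partial_t\cG)\nabla\omega,\nabla\omega)=\cC(u,W_Z,W_Z)+O(A^2\nu^2).
\]
\end{enumerate}
\end{prop}

We prove this in Sections \ref{sec:WB} and \ref{sec:WW}. In the rest of this section we deduce the energy estimate.

\begin{prop}\label{prop:energy}
Under \eqref{boot}, $\norm{W_Z(t)}_{L^2}^2\lesssim\norm{W_Z(0)}_{L^2}^2+\nu^3$ for $Z\in\mathcal Z$ and $t\in[0,T]$.
\end{prop}

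\subsection{Admissible forms}
Let $H_\lambda=P_{>C\jb\lambda}$ with $C$ large. We split an admissible form as $\cC=\cC^{\rm hi}+\cC^{\rm lo}$, where $\cC^{\rm hi}=\sum_\lambda\cC_\lambda(u,H_\lambda w,H_\lambda w')$. By (b), $\cC^{\rm hi}$ is given by pseudodifferential operators of order $0$ and size $A$. In the $\lambda$-th term of $\cC^{\rm lo}$ all frequencies are $\lesssim\jb\lambda$, and we can use (a) and H\"older's inequality. Thus
\begin{equation}\label{crude}
|\cC^{\rm hi}(u,w,w')|\lesssim A\norm w_{L^2}\norm{w'}_{L^2},\qquad|\cC^{\rm lo}(u,w,w')|\lesssim A\norm w_{H^{-1/2}}\norm{w'}_{H^{-1/2}}.
\end{equation}
The same splitting and (S1) give
\begin{equation}\label{Qorder}
\norm{Q(u_\lambda,w)}_{L^2}\lesssim\jb\lambda^K\norm{u_\lambda}_{L^\infty}\norm w_{H^1}.
\end{equation}

\begin{lem}\label{lem:source}
There are admissible forms $\cC_{ZZ'}$ such that
\[
(F_Z,w')=\sum_{Z'\in\mathcal Z}\cC_{ZZ'}(u,W_{Z'},w')+O(A^2\nu\norm{w'}_{L^2}).
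\]
In particular, $\norm{F_Z}_{L^2}\lesssim A\nu$.
\end{lem}

\begin{proof}
Let $\tilde P_\lambda=P_\lambda+2P_{>\lambda}$. By symmetry, the sum in (S3) equals
\[
\sum_{0<\gamma<\alpha}\binom\alpha\gamma\sum_\lambda Q\big(P_\lambda u_{(\gamma)},\tilde P_\lambda u_{(\alpha-\gamma)}\big).
\]
In the first argument we replace $P_\lambda u_{(\gamma)}$ by $\partial^\gamma u_\lambda$. This matters only if $|\gamma|=N-1$. Then the second argument is some $\partial_ju$ and has the higher frequency. We place it in $L^\infty$, and by \eqref{Qorder} and (S2) the error is $O_{L^2}(A^2\nu\delta^N)$.

In the second argument we write, with multinomial coefficients $c_{\gamma'}$,
\[
u_{(\alpha-\gamma)}=\sum_{|\gamma'|=|\gamma|}c_{\gamma'}\,\Delta^{-|\gamma|}\partial^{\gamma'}\big(\partial^{\gamma'}u_{(\alpha-\gamma)}\big),
\]
and replace $\partial^{\gamma'}u_{(\alpha-\gamma)}$ by $W_{\alpha-\gamma+\gamma'}$. By (S2), the difference is $O(A\nu\delta^N)$ in $L^2$ if $|\gamma|=1$, and in $H^{-1/2}$ if $|\gamma|\ge2$. For $|\xi|\gtrsim\lambda$ we have $(\lambda/|\xi|)^{|\gamma|}\lesssim(\jb\lambda/\jb\xi)^{\min(|\gamma|,2)}$. So by \eqref{Qorder} the error is again $O_{L^2}(A^2\nu\delta^N)$.

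We are left with the forms $\sum_\lambda(Q(\partial^\gamma u_\lambda,\tilde P_\lambda\Delta^{-|\gamma|}\partial^{\gamma'}w),w')$. They satisfy (a) after moving a factor $\lambda^{|\gamma|}$ from the first argument to the second. They satisfy (b) by (S1), since $|\gamma|\ge1$.
\end{proof}

\begin{lem}\label{lem:sym}
There are a real symbol $\sigma$ of order $\frac12$ and size $A$, and functions $\tilde W_Z=W_Z+O_{L^2}(A\nu)$, such that
\[
(\partial_t+i\Lambda+\mathcal L)\tilde W_Z=O_{L^2}(A\nu),\qquad\mathcal L=V\cdot\nabla+i\Op(\sigma).
\]
\end{lem}

\begin{proof}
Let $\chi(\xi)$ vanish near $0$ and equal $1$ for $|\xi|\ge1$. The symbols $\sigma_1=\chi\,\mathfrak a/\cA_0$ and $\sigma_2=\chi\,\xi\cdot\mathfrak g\xi/(\cG_0|\xi|^2)$ are real, of order $0$ and size $A$. Write $W_Z=w_1+iw_2$ with $w_1,w_2$ real. By \eqref{linsys}, (S4), Lemma \ref{lem:source} and symbolic calculus,
\[
(\partial_t+V\cdot\nabla)w_1=\Op((1+\sigma_2)\Lambda)w_2,\qquad(\partial_t+V\cdot\nabla)w_2=-\Op((1+\sigma_1)\Lambda)w_1
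\]
modulo $O_{L^2}(A\nu)$. The singularities of the multipliers at $\xi=0$ are harmless here: only $\nabla\omega$ occurs in the perturbative terms, so their low-frequency parts are $O_{L^2}(A\nu)$. We take
\[
\tilde W_Z=\Op(\sqrt{1+\sigma_1})w_1+i\Op(\sqrt{1+\sigma_2})w_2,\qquad\sigma=\big(\sqrt{(1+\sigma_1)(1+\sigma_2)}-1\big)\Lambda .
\]
The commutators with $\partial_t+V\cdot\nabla$ and the composition errors have order $\le0$ and size $A$.
\end{proof}

\begin{lem}\label{lem:nf}
If $\cC$ is admissible and $Z,Z'\in\mathcal Z$, then $|\int_0^t\cC(u,W_Z,W_{Z'})\,dt'|\lesssim\nu^3$ for $t\le T$.
\end{lem}

\begin{proof}
By \eqref{A}, integrands that are $O(A^2\nu^2)$ are acceptable.

\subsubsection*{Control of $\cC^{\rm lo}$}
By \eqref{crude} and (S2), we may replace $W_Z,W_{Z'}$ by $Zu,Z'u$. Decompose the three factors into frequencies $\lambda_1$ and $\lambda_2,\lambda_3\lesssim\jb{\lambda_1}$. By symmetry, assume $\lambda_2\le\lambda_3$, so that $a_0=a$. The derivative in (a) cancels the factor $1/b$ in Proposition \ref{prop:tri}. Each term is therefore
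\[
\lesssim\jb{\lambda_1}^K(\lambda_1/a)^{\frac18}\norm{u_{\lambda_1}}_\sharp\norm{Zu_{\lambda_2}}_{V^q}\norm{Z'u_{\lambda_3}}_{V^q}.
\]
If $\lambda_2\gg\lambda_1$, then $\lambda_3\sim\lambda_2$, and we use the Cauchy--Schwarz inequality. Otherwise $\lambda_3\sim\lambda_1$, and we use $\sum\ell_2^{-1/8}/\mathrm w_0(\lambda_2)\lesssim1$. By \eqref{env}, the total is $\lesssim\nu^2\sum\jb{\ell_1}^{K+2L+1}\norm{u_{\lambda_1}}_\sharp\lesssim\nu^3$.

\subsubsection*{Control of $\cC^{\rm hi}$}
By \eqref{crude}, we may replace $W_Z,W_{Z'}$ by $\tilde W_Z,\tilde W_{Z'}$. Treat one choice of signs at a time. After a complex conjugation, the signs are $(\iota_1,\iota_2,-)$. We include the cutoffs $H_\lambda$ in $m_\lambda$, and set
\[
\Phi=\Lambda(\xi+\xi_1)-\iota_1\Lambda(\xi_1)-\iota_2\Lambda(\xi).
\]
On the support of $m_\lambda$ we have $|\Lambda(\xi+\xi_1)-\Lambda(\xi)|\lesssim\lambda|\xi|^{-1/2}\ll\Lambda(\xi_1)$. So $|\Phi|\sim\Lambda(\lambda)$ if $\iota_2=+$, and $|\Phi|\sim|\xi|^{1/2}$ if $\iota_2=-$. In both cases $|\partial_{\xi_1}^\beta\partial_\xi^\gamma\Phi|\lesssim|\Phi|\lambda^{-|\beta|}|\xi|^{-|\gamma|}$. Let $\mathcal B[u]$ be the operator with symbol
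\[
\sum_\lambda\frac1{(2\pi)^2}\int e^{ix\cdot\xi_1}\frac{m_\lambda(\xi_1,\xi)}{i\Phi}\,\widehat{u_\lambda^{\iota_1}}(\xi_1)\,d\xi_1 .
\]
The factor $\lambda$ in (b) compensates for the smallness of $\Phi$. Hence $\mathcal B=\mathcal B[u]$ has size $A$. Its order is $0$ if $\iota_2=+$, and $-\frac12$ if $\iota_2=-$. By (S1), $\mathcal B[\mathcal N]$ has size $A^2$. Lemma \ref{lem:sym} now shows that $\frac d{dt}(\mathcal B\tilde W_Z^{\iota_2},\tilde W_{Z'})$ equals the term of $\cC^{\rm hi}$ under consideration, plus
\[
-\big((\mathcal B\mathcal L^{\iota_2}+\mathcal L^*\mathcal B)\tilde W_Z^{\iota_2},\tilde W_{Z'}\big)+O(A^2\nu^2),
\]
where $\mathcal L^+=\mathcal L$ and $\mathcal L^-w=\overline{\mathcal L\bar w}$.

The operator $\mathcal B\mathcal L^{\iota_2}+\mathcal L^*\mathcal B$ has order $0$ and size $A^2$. For $\iota_2=+$ this holds because it equals $[\mathcal B,\mathcal L]+(\mathcal L+\mathcal L^*)\mathcal B$, and $V$ and $\sigma$ are real. For $\iota_2=-$ the transport terms still form a commutator, and the terms containing $\sigma$ have order $0$. Finally, the boundary terms are $O(A\nu^2)=O(\nu^3)$.
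\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}
By (S4), the energy $\mathcal E=(\cA\dot h,\dot h)+(\cG\nabla\omega,\nabla\omega)$ is comparable to $\norm{W_Z}_{L^2}^2$. By \eqref{linsys},
\begin{align*}
\frac{d\mathcal E}{dt}={}&((\partial_t\cA)\dot h,\dot h)+((\partial_t\cG)\nabla\omega,\nabla\omega)+2(\cA\dot h,f)+2(\cG\nabla\omega,\nabla g)\\
&-2(\cA\dot h,\dv(V\dot h))-2(\cG\nabla\omega,\nabla(V\cdot\nabla\omega)).
\end{align*}
The source terms equal $2\re(F_Z,W_Z)+O(A^2\nu^2)$. By (S4) and Lemma \ref{lem:source}, the first line is thus a sum of admissible forms, up to $O(A^2\nu^2)$.

In the second line we may replace $(\cA,\cG,V)$ by $(\cA_0,\cG_0,v)$ with the same error. Indeed, $\cA$ and $\cG$ are self-adjoint, so after symmetrization $V\cdot\nabla$ enters only through its commutators with them, and these have the orders of $\cA_0$ and $\cG_0$. The two resulting forms satisfy (a). With $\xi'=\xi+\xi_1$, their symmetrized symbols in terms of $\re W_Z$ and $\im W_Z$ are constant multiples of
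\[
\hat v(\xi_1)\cdot\frac{\cA_0(\xi')\xi'-\cA_0(\xi)\xi}{\sqrt{\cA_0(\xi)\cA_0(\xi')}}
\qquad\text{and}\qquad
\hat v(\xi_1)\cdot\frac{\cG_0(\xi')|\xi'|^2\xi-\cG_0(\xi)|\xi|^2\xi'}{|\xi||\xi'|\sqrt{\cG_0(\xi)\cG_0(\xi')}} .
\]
The numerators vanish at $\xi_1=0$, so (b) follows from the mean value theorem. We conclude by Lemma \ref{lem:nf} and \eqref{A}. \qed

\section{The Whitham--Boussinesq system}\label{sec:WB}

\begin{proof}[Proof of Proposition \ref{prop:S} for \eqref{WB}]
Here $u=\T^{1/2}h+i|D|\varphi$, $\cR=0$, and
\[
Q(u,u)=-\T^{\frac12}\dv(hv)-\tfrac i2|D|\big(|v|^2\big),\qquad h=\T^{-\frac12}\re u,\quad v=\nabla|D|^{-1}\im u .
\]
This gives (S1). Since $W_Z=Zu$, (S2) is trivial. The linearization of \eqref{WB} is \eqref{linsys} with
\[
V=v,\qquad\cG=1+h,\qquad\cA=\T .
\]
Hence (S3) follows from rotation invariance and the Leibniz rule, with no error term. In (S4) we take $\mathfrak a=0$ and $\mathfrak g=h$. We have $\partial_t\cG=|D|\im u-\dv(hv)$, where the last term has size $A^2$. The form $\int(|D|\im u)\,|\nabla\omega|^2dx$ is admissible because $\nabla\omega=\nabla|D|^{-1}\im W_Z$.
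\end{proof}

\section{The water waves equations}\label{sec:WW}

\subsection{The Dirichlet--Neumann operator}
Write $G(h)=G_1[h]$. Let $r$ be a large absolute non-integer, with $k_0\gg r$.

\begin{lem}\label{lem:DN}
We have $G(h)\varphi=-\dv(\cG(h)\nabla\varphi)$ with $\cG(0)=\T$. The map $h\mapsto\cG(h)$ is bounded and holomorphic on a small complex ball of $C^{r+1}$, with values in the operators of order $-1$ and in the bounded operators on $C^r$. For real $h$, the operator $\cG(h)$ is real and self-adjoint. There is a Hermitian symbol $\mathfrak g$ of order $-1$, depending smoothly on $(h,\nabla h)(x)$ and vanishing with them, such that $\cG(h)-\T-\Op(\mathfrak g)$ has order $-2$ and size $\norm h_{C^{r+1}}$.
\end{lem}

\begin{proof}
We flatten the fluid domain by $(x,y)\mapsto(x,y+(1+y)h(x))$, $-1<y<0$. The Dirichlet form becomes $\int(I+\sM)\nabla_{x,y}\Psi\cdot\nabla_{x,y}\Psi$, where
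\[
\sM=\begin{pmatrix}hI_2&-(1+y)\nabla h\\-(1+y)\nabla h^{T}&\dfrac{(1+y)^2|\nabla h|^2-h}{1+h}\end{pmatrix}.
\]
Let $\mathcal K=L^2(-1,0)^3$. The gradient of the harmonic extension of $\varphi$ to the flat strip is $E(D)\nabla\varphi$, where
\[
E(\xi)v=\Big(\frac{\cosh((1+y)|\xi|)}{\cosh|\xi|}\,v,\ -i\,\frac{\sinh((1+y)|\xi|)}{|\xi|\cosh|\xi|}\,\xi\cdot v\Big).
\]
This is a smooth symbol of order $-\frac12$ with values in $\mathcal L(\mathbb C^2,\mathcal K)$.

Let $\mathsf D_\xi f=(i\xi f,f')$ on $\{f\in H^1(-1,0):f(0)=0\}$. The orthogonal projection of $\mathcal K$ onto its range is $\Pi(\xi)=\mathsf D_\xi(\mathsf D_\xi^*\mathsf D_\xi)^{-1}\mathsf D_\xi^*$. Poincar\'e's inequality gives $\norm f_{L^2}\lesssim\jb\xi^{-1}\norm{\mathsf D_\xi f}_{\mathcal K}$, so $\Pi$ is a smooth $\mathcal L(\mathcal K)$-valued symbol of order $0$. Such symbols act on Hilbert space valued $H^s$ and $C^r$, and obey the usual symbolic calculus.

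The elliptic problem states that $\nabla_{x,y}\Psi-E\nabla\varphi$ lies in the range of $\Pi=\Pi(D)$, and that $\Pi(I+\sM)\nabla_{x,y}\Psi=0$. Since $\Pi E\nabla\varphi=0$, its solution is $\nabla_{x,y}\Psi=(I+\Pi\sM)^{-1}E\nabla\varphi$. Green's formula reads $(G(h)\varphi,\varphi')=((I+\sM)\nabla_{x,y}\Psi,E\nabla\varphi')$. We may therefore take
\begin{equation}\label{G}
\cG(h)=\T+E^*\sM(I+\Pi\sM)^{-1}E .
\end{equation}
The Neumann series gives the holomorphy and the self-adjointness.

Let $e(x,\xi)=(I+\Pi(\xi)\sM(x))^{-1}E(\xi)$. Then $(I+\Pi\sM)\Op(e)-E$ has order $-\frac32$, and hence so has $\Op(e)-(I+\Pi\sM)^{-1}E$. The last assertion follows with $\mathfrak g=E(\xi)^*\sM(x)e(x,\xi)$.
\end{proof}

\subsection{The linearized equations}
Let $z=(h,v)$, and write the system as $\partial_th=\cH_1(z)$, $\partial_t\varphi=\cH_2(z)$. Here $\cH_1=-\dv(\cG(h)v)$ and
\begin{equation}\label{BV}
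B=\frac{\cH_1+\nabla h\cdot v}{1+|\nabla h|^2},\qquad V=v-B\nabla h,\qquad\cH_2=-h-\frac12|v|^2+\frac12(1+|\nabla h|^2)B^2 .
\end{equation}
These are holomorphic functions of $z$ in H\"older spaces, with a bounded loss of derivatives. By translation invariance and the chain rule, $\nabla(\cG(h)v)$ has size $\delta A$. Hence $B$ has size $\delta A$.

For a variation $\dot z=(\dot h,\dot v)$ with $\dot v=\nabla\dot\varphi$, put $\omega=\dot\varphi-B\dot h$. Then
\begin{align}
d\cH_1(z)\dot z&=-\dv(\cG\nabla\omega+V\dot h),\label{d1}\\
d\cH_2(z)\dot z-B\,d\cH_1(z)\dot z&=-\dot h-V\cdot(\dot v-B\nabla\dot h).\label{d2}
\end{align}
The first identity is the shape derivative formula of Lannes \cite{Lannes05}, \cite[Chapter 3]{Lannes}. The second follows by differentiating \eqref{BV}. So the linearized system is \eqref{linsys}, with
\[
\cG=\cG(h),\qquad\cA=1+\partial_tB+V\cdot\nabla B .
\]
From \eqref{BV} and \eqref{d1}, the variations of $B$ and $V$ are
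\begin{equation}\label{dB}
\dot B=\frac{-\dv(\cG\nabla\omega)+\nabla h\cdot\nabla\omega+\dot h(\nabla h\cdot\nabla B-\dv V)}{1+|\nabla h|^2},\qquad\dot V=\nabla\omega+\dot h\nabla B-\dot B\nabla h .
\end{equation}
No derivative of $\dot h$ appears in \eqref{dB}.

Formulas \eqref{d1}--\eqref{d2} show that $d\cH(z)$ is a bounded holomorphic operator-valued function of $z$ in a ball of $C^{r+1}$. Cauchy's estimates give, for $1\le k\le N$ and $|s|\le2$,
\begin{equation}\label{multi}
\norm{|D|^{-1}d^k\cH_1(z)(z_1,\dots,z_k)}_{H^{s+1}}+\norm{d^k\cH_2(z)(z_1,\dots,z_k)}_{H^s}
\lesssim\norm{z_1}_{H^{s+1}\times H^s}\prod_{j\ge2}\norm{z_j}_{C^{r+1}}.
\end{equation}
We gain a factor $A$ if we subtract the value at $z=0$, and a factor $A^2$ if we subtract the first-order Taylor polynomial in $z$.

\subsection{Proof of Proposition \ref{prop:S} for \eqref{WW}}
By \eqref{BV} and \eqref{d1}, the quadratic part of the equation for $u=h+i\Lambda\varphi$ is
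\begin{equation}\label{Qww}
Q(u,u)=-\dv(h\nabla\varphi)-\Lambda^2(h\Lambda^2\varphi)-\tfrac i2\Lambda\big(|\nabla\varphi|^2-(\Lambda^2\varphi)^2\big).
\end{equation}

\subsubsection*{Proof of (S2)}
By \eqref{boot} and interpolation, $\norm{Zh}_{L^2}\le\nu$ and $\norm{\partial^\beta h}_{H^1}\lesssim\nu\delta^{N-1}$ for $|\beta|=N-1$. Since $B$ has size $\delta A$, (S2) follows from
\[
W_Z-Zu=-i\Lambda(BZh),\qquad\partial_jW_\beta-W_{\beta+e_j}=-i\Lambda(\partial_jB\,\partial^\beta h).
\]
Using also $\norm u_{L^2}\lesssim\nu$ for the frequencies below $\delta$, we deduce
\begin{equation}\label{top}
\norm{Zu}_{H^{-1/2}}\lesssim\nu,\qquad\norm{\partial^\beta u}_{L^2}+\norm{W_\beta}_{H^1}\lesssim\nu\delta^{N-1}.
\end{equation}

\subsubsection*{Proof of (S3)}
The case $Z=\Omega$ follows from rotation invariance. For $|\alpha|=N$, the chain rule gives $\partial^\alpha\cH(z)=d\cH(z)\partial^\alpha z+(R_1,R_2)$, and then $\delta^NF_Z=\mathcal U(R_1,R_2-BR_1)$. Here $(R_1,R_2)$ is a linear combination of terms
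\begin{equation}\label{faa}
d^k\cH(z)(\partial^{\alpha_1}z,\dots,\partial^{\alpha_k}z),\qquad k\ge2,\quad\alpha_j\ne0,\quad\sum\alpha_j=\alpha .
\end{equation}

Suppose first that all $|\alpha_j|\le N-2$. Decompose the arguments dyadically, and sum over the frequency of the first argument that carries the largest one. By symmetry, call this argument the first. Let $\lambda$ be the largest of the other frequencies $\lambda_j$. By \eqref{top},
\[
\norm{P_{\gtrsim\lambda}\partial^{\alpha_1}u}_{H^{3/2}}\lesssim\lambda^{|\alpha_1|-N}\jb\lambda^2\nu\delta^N,\qquad\prod_{j\ge2}\lambda_j^{|\alpha_j|}\le\lambda^{N-|\alpha_1|}.
\]
So \eqref{multi} with $s=\frac12$ bounds \eqref{faa} by $A^{k-1}\nu\delta^N$. Up to $O_{L^2}(A^2\nu\delta^N)$, we can thus discard the terms with $k\ge3$ and the contribution to $BR_1$, and replace $d^2\cH(z)$ by $d^2\cH(0)$. What remains is the part of the sum in (S3) with $2\le|\gamma|\le N-2$.

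The other terms in \eqref{faa} are $d^2\cH(z)(z',\dot z)$, with $z'=(h',v')=\partial_jz$ and $\dot z=\partial^\beta z$, $|\beta|=N-1$. Differentiating \eqref{d2}, we find
\[
(d^2\cH_2-B\,d^2\cH_1)(z',\dot z)=\dot B\,\big(d\cH_1(z)z'+V\cdot\nabla h'\big)-\dot V\cdot(v'-B\nabla h').
\]
By this formula, \eqref{dB}, and \eqref{multi} with $s=0$, the map
\[
(\dot h,\nabla\omega)\longmapsto\big(d^2\cH_1,\ d^2\cH_2-B\,d^2\cH_1\big)(z',\dot z)
\]
is bounded from $H^1\times H^{1/2}$ to $L^2\times H^{1/2}$. Its norm is $\lesssim\norm{z'}_{C^{r+1}}\lesssim\delta A$, and it is holomorphic in $z$. We may therefore set $z=0$ in it, with an error $\lesssim\delta A^2\norm{W_\beta}_{H^1}\lesssim A^2\nu\delta^N$. After applying $\mathcal U$, the value at $z=0$ is $2Q(\partial_ju,W_\beta)$. This gives the remaining terms in (S3).

\subsubsection*{Proof of (S1)}
We have $\mathcal N=-\dv((\cG-\T)v)+i\Lambda(\cH_2+h)$, which has the required form. By \eqref{Qww}, $Q$ has degree $0$. The symbol bound is clear, except when $\varphi$ has the high frequency in the first two terms of \eqref{Qww}. There we use the cancellation
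\begin{equation}\label{cancel}
\xi\cdot(\xi+\xi_1)-\Lambda^2(\xi)\Lambda^2(\xi+\xi_1)=O(\jb{\xi_1}|\xi|),\qquad|\xi|\gg\jb{\xi_1},
\end{equation}
which holds with the corresponding bounds on derivatives.

To bound $Z\cR$, apply \eqref{multi} with $s=-\frac32$ to $(d\cH(z)-d\cH(0)-d^2\cH(0)z)Zz$, and use \eqref{top}. If $Z\ne\Omega$, we must also bound the terms \eqref{faa} minus their quadratic parts. This was done above when all $|\alpha_j|\le N-2$. For the other terms we use \eqref{multi} with $s=-1$ and \eqref{top}.

It remains to gain the factor $\delta$ in the bound for $\cR$. Let $\sM_1$ be the linear part of $\sM$. By \eqref{G}, the part of $\cG(h)v$ of degree at least three is
\[
E^*(\sM-\sM_1)Ev-E^*\sM(I+\Pi\sM)^{-1}\Pi\sM Ev .
\]
We have $Ev=(v,0)+O_{L^2}(\delta\nu)$. The only nonzero entry of $\sM-\sM_1$ is the last diagonal one, so the first term is $O_{L^2}(\delta A^2\nu)$. Next, $\sM Ev=(hv,0)+O_{L^2}(\delta A\nu)$. Since $\Pi(0)$ annihilates horizontal vectors, $\norm{\Pi(hv,0)}_{L^2}\lesssim\norm{\nabla(hv)}_{L^2}\lesssim\delta A\nu$. So the second term obeys the same bound.

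The corresponding part of $\cH_2$ is $\frac12\big((1+|\nabla h|^2)B^2-(\Lambda^2\varphi)^2\big)$. It is $O_{L^2}(\delta A^2\nu)$, because $B$ and $\Lambda^2\varphi$ have size $\delta A$ and $\norm{B-\Lambda^2\varphi}_{L^2}\lesssim A\nu$.

\subsubsection*{Proof of (S4)}
We express time derivatives through the equations. Up to errors of size $A^2$,
\[
\partial_th=\Lambda^2\varphi,\qquad\cA-1=-\Lambda^2h,\qquad\partial_t\cA=-\Lambda^4\varphi,\qquad\partial_t\cG=d\cG(0)\Lambda^2\varphi .
\]
With Lemma \ref{lem:DN} and $\mathfrak a=\cA-1$, this gives the assertions on the coefficients. By \eqref{d1} at $h=0$, the cubic form in (S4) is
\[
-\int(\Lambda^3\im u)\,\dot h^2\,dx+\int(\Lambda\im u)\big(|\nabla\omega|^2-(\Lambda^2\omega)^2\big)\,dx .
\]
Since $\omega=\Lambda^{-1}\im W_Z$, it is admissible by \eqref{cancel}. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:global}}
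We work in the variables \eqref{scaling}, with $\nu_0=\epsilon\mathcal D/\delta\le c$.

We use the standard local theory at $\epsilon=\mu=1$; see \cite{Lannes05,Lannes,ABZ,ABZ2} for \eqref{WW} and \cite{Paulsen,PSTT} for \eqref{WB}. Schwartz data with $(h,v)$ small in $H^{10}$ have positive depth and satisfy the Taylor sign condition. They generate a unique solution $(h,\varphi)\in C^1([0,T^*);H^\infty)$, which continues as long as $(h,v)$ remains small in $H^{10}$. On compact time intervals, the solution depends on the data in a Lipschitz way, with a finite loss of derivatives. Comparing it with its rotations shows that $\Omega(h,\varphi)$ also belongs to $C^1([0,T^*);H^\infty)$.

The choice of $\mathcal D$ ensures that $u_\lin=S(t)u(0)$ satisfies
\begin{equation}\label{data}
\norm{u_\lin}_{X^N}+\norm{\Omega u_\lin}_{X^0}+\max_{Z\in\mathcal Z}\big(\norm{Zu(0)}_{L^2}+\norm{W_Z(0)}_{L^2}\big)\lesssim\nu_0 .
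\end{equation}
For the last term we used $\norm{\Lambda(BZh)}_{L^2}\lesssim A\norm{Zh}_{H^{1/2}}\lesssim\nu_0^2$ at $t=0$.

\begin{lem}\label{lem:boot}
Suppose that \eqref{boot} holds on $[0,T]$ with $\nu\ge\nu_0$ small. Then its left-hand side is $\lesssim\nu_0+\nu^{3/2}$. Moreover,
\begin{equation}\label{nl}
\norm{u-u_\lin}_{Y^N}+\norm{\Omega(u-u_\lin)}_{Y^0}\lesssim\nu^2,\qquad\norm{\cI\cR}_{Y^{N/8}}\lesssim\nu^3\delta^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $u-u_\lin=\cI Q(u,u)+\cI\cR$ and $\Omega Q(u,u)=2Q(u,\Omega u)$. Corollary \ref{cor:Q} handles the quadratic terms. By (S1), (V4) and \eqref{A},
\[
\norm{P_\lambda\cI\cR}_{V^p}\lesssim\nu^3\delta^{\frac12}\lambda\jb\lambda^2\min(\delta,\ell^{-N}),\qquad\norm{P_\lambda\cI\Omega\cR}_{V^p}\lesssim\nu^3\lambda\jb\lambda^2 .
\]
This gives the first bound in \eqref{nl}. It also gives the second, since $\lambda=\delta\ell$ and $\min(\delta,\ell^{-N})\lesssim\delta^{1/2}\jb\ell^{-N/2}$.

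By (V1) and \eqref{nl}, the frequencies $\lambda\le1$ contribute $O(\nu^2)$ to $\norm{u-u_\lin}_{X^N}$. For $\lambda>1$, put $w=\mathrm w_N(\lambda)P_\lambda(u-u_\lin)$. Then $\norm w_{V^p}\lesssim\nu^2\lambda^{L+K}$ by \eqref{nl}, and $\norm w_{L^\infty L^2}\lesssim\nu\lambda^{1/2}$ by \eqref{boot}, (S2) and \eqref{data}. So (V1) and \eqref{L} give
\[
\norm w_{V^q}\lesssim\nu^{1+\frac pq}\lambda^{(L+K)\frac pq+\frac12}\le\nu^{\frac32}\lambda^{L-1}.
\]
Hence $\norm{u-u_\lin}_{X^N}\lesssim\nu^{3/2}$. The same argument bounds $\norm{\Omega(u-u_\lin)}_{X^0}$. Proposition \ref{prop:energy} and \eqref{data} complete the proof.
\end{proof}

\subsubsection*{Conclusion}
On compact time intervals, $P_\lambda\mathcal N$ and $P_\lambda\Omega\mathcal N$ are $O_{L^2}(\lambda\jb\lambda^{-k})$ for every $k$. So the left-hand side of \eqref{boot} is finite and continuous in $T$. By \eqref{data}, it is $O(\nu_0)$ as $T\to0$. Take $\nu=C_1\nu_0$ with $C_1$ large, and then take $c$ small. By Lemma \ref{lem:boot} and continuity, \eqref{boot} holds for all $T<T^*$. Thus $(h,v)$ stays small in $H^{10}$, and $T^*=\infty$.

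Let $\mathsf u=u$ for \eqref{WW} and $\mathsf u=\T^{-1/2}u$ for \eqref{WB}. Then $\mathsf u(t,x)=\epsilon U(\delta t,\delta x)$, and therefore
\begin{equation}\label{back}
\norm{U(\delta t)}_{H^s}=\frac\delta\epsilon\norm{\jb{D/\delta}^s\mathsf u(t)}_{L^2}.
\end{equation}
In both cases, \eqref{boot}, (S2) and \eqref{nl} give
\begin{equation}\label{final}
\norm{\mathsf u_\lambda}_{L^\infty L^2}\lesssim\frac{\nu\jb\lambda^{1/2}}{\mathrm w_N(\lambda)},\qquad
\norm{P_\lambda(\mathsf u-S(t)\mathsf u(0))}_{V^p}\lesssim\frac{\nu^2\jb\lambda^{L+K+1}}{\mathrm w_N(\lambda)} .
\end{equation}
(For \eqref{WB}, recall that $W_Z=Zu$.) These bounds imply \eqref{bounds}. Each $S(-t)\mathsf u_\lambda(t)$ has finite $p$-variation on $[0,\infty)$, so it converges in $L^2$. The first bound in \eqref{final} and dominated convergence give scattering in $H^{N-1}$. \qed

\subsection{Proof of Theorem \ref{thm:valid}}
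Let $u$, $Q$ and $\cR$ refer to \eqref{WW}, and let $u^\flat$ be the function $\mathsf u$ for \eqref{WB}. Both are global, both satisfy \eqref{env} with $\nu\sim\nu_0$, and $u^\flat(0)=u(0)$. We have $(\partial_t+i\Lambda)u^\flat=Q^\flat(u^\flat,u^\flat)$, where for a function $w=h+i\Lambda\varphi$,
\[
Q^\flat(w,w)=-\dv(h\T\nabla\varphi)-\tfrac i2\Lambda\T^{-1}\big(|\T\nabla\varphi|^2\big).
\]
This operator has degree $0$. By \eqref{Qww}, the difference $Q'=Q-Q^\flat$ is
\begin{equation}\label{Qdiff}
\begin{aligned}
Q'(w,w)={}&-\dv\big(h(1-\T)\nabla\varphi\big)-\Lambda^2(h\Lambda^2\varphi)+\tfrac i2\Lambda\big((\Lambda^2\varphi)^2\big)\\
&-\tfrac i2\Lambda\big(|\nabla\varphi|^2-\T^{-1}(|\T\nabla\varphi|^2)\big).
\end{aligned}
\end{equation}
The multipliers $(\T^{\pm1}-1)|D|^{-2}$ and $\Lambda|D|^{-1}$ are standard, so $Q'$ has degree $2$. The function $d=u-u^\flat$ satisfies
\begin{equation}\label{d}
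d=\cI Q^\flat(u+u^\flat,d)+\cI Q'(u,u)+\cI\cR .
\end{equation}
Let $s=N/10$. Corollary \ref{cor:Q} and \eqref{nl} give $\norm d_{Y^s}\lesssim\nu\norm d_{X^s}+\nu^2\delta^2$. For $\lambda>1$, the second bound in \eqref{final}, applied to $u$ and to $u^\flat$, gives
\begin{equation}\label{dhigh}
\mathrm w_s(\lambda)\norm{d_\lambda}_{V^q}\lesssim\nu^2\delta^2\lambda^{-1}.
\end{equation}
Hence $\norm d_{X^s}\lesssim\norm d_{Y^s}+\nu^2\delta^2\lesssim\nu\norm d_{X^s}+\nu^2\delta^2$. The left-hand side is finite and $\nu$ is small, so
\begin{equation}\label{dX}
\norm d_{X^s}\lesssim\nu^2\delta^2 .
\end{equation}
Together with \eqref{dhigh}, this gives $\sup_t\norm{\jb{D/\delta}^sd(t)}_{L^2}\lesssim\nu^2\delta^2\sim\epsilon^2\mathcal D^2$. The theorem follows from \eqref{back}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
By \eqref{nl}, $\norm{u-u_\lin}_{X^2}\lesssim\nu^2$. Therefore Corollary \ref{cor:Q}, \eqref{nl}, \eqref{d} and \eqref{dX} give, in $L^\infty L^2$ and at frequencies comparable to $\delta$,
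\begin{equation}\label{iter}
u-u_\lin=\cI Q(u_\lin,u_\lin)+O(\nu^3),\qquad d=\cI Q'(u_\lin,u_\lin)+O(\nu^3\delta^2).
\end{equation}
We return to the original variables. Up to a factor of constant modulus, the Fourier transforms of the two main terms are $\epsilon I$ and $\epsilon\mu I$, where
\[
I(t,\xi)=\sum_{\iota_1,\iota_2}\int_0^t\!\!\int e^{i\tau\Phi}\,m_{\iota_1\iota_2}\,\widehat{\zeta_0}(\xi_1)\widehat{\zeta_0}(\xi-\xi_1)\,d\xi_1\,d\tau,\qquad
\Phi=\Lambda_\mu(\xi)-\iota_1\Lambda_\mu(\xi_1)-\iota_2\Lambda_\mu(\xi-\xi_1).
\]
The symbols $m$ are $\delta^{-1}Q(\delta\,\cdot)$ in the first case and $\delta^{-3}Q'(\delta\,\cdot)$ in the second. Let $2\le|\xi|\le\frac{11}5$. The symbols are then smooth on the support, uniformly in $\mu$. Unless $\iota_1=\iota_2=+$, we have $\Phi\gtrsim1$, and the contribution to $I$ is $O(1)$.

Let $\iota_1=\iota_2=+$. As a function of the angle between $\xi_1$ and $\xi$, the phase can be critical on the support only at angle $0$, and this critical point is uniformly nondegenerate. There $\Phi=O(\mu)$. With $\rho=|\xi|$, $\rho_1=|\xi_1|$ and $\rho_2=\rho-\rho_1$, formulas \eqref{Qww} and \eqref{Qdiff} give at that point
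\[
m_{++}=-\frac{3i\rho}8+O(\mu)\qquad\text{and}\qquad m_{++}=\frac{i\rho}{24}(2\rho^2+\rho_1\rho_2)+O(\mu),
\]
respectively. By stationary phase, for $\tau\ge1$ the integral in $\xi_1$ equals
\[
\tau^{-\frac12}e^{-i\pi/4}\int e^{iO(\mu\tau)}\,\beta(\rho,\rho_1)\,m_{++}\,\widehat{\zeta_0}(\rho_1)\widehat{\zeta_0}(\rho_2)\,d\rho_1+O(\tau^{-\frac32}),
\]
with a positive factor $\beta\sim1$. For $\tau\le t=c_1/\mu$ with $c_1$ small, the argument of the integrand is nearly constant. Hence, for small $\mu$, we have $|I(t,\xi)|\gtrsim\mu^{-1/2}$ on a fixed annulus.

The main terms in \eqref{iter} thus have $L^2$-norms $\gtrsim\epsilon/\sqrt\mu$ and $\gtrsim\epsilon\sqrt\mu$ in the original variables. By \eqref{back}, the error terms are smaller by a factor $O(\epsilon/\sqrt\mu)$. \qed

\end{document}
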